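# Suslin's conjecture on the Hurewicz map from Quillen to Milnor K-theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suslin conjectured in 1984 that, for an infinite field $F$, the Hurewicz map $K_n(F)\to K_n^M(F)$ has image $(n-1)!\,K_n^M(F)$. This was known only in degrees $n\le5$, with restrictions on the characteristic. We prove it in all degrees and all characteristics. We also show that the same statement holds for all local algebras over an infinite field $k$ if and only if $(n-1)!\neq0$ in $k$.

## 1. Introduction

The *torus class* of commuting elements $g_1,\dots,g_n$ of a group $G$ is the image in $H_n(G,\mathbb Z)$ of the fundamental class of $B\mathbb Z^n$. Let $A$ be a local ring with infinite residue field. By [Su1, NS], there are isomorphisms
$$H_n(GL_nA)\cong H_n(GL\,A),\qquad K_n^M(A)\cong \operatorname{coker}\big(H_n(GL_{n-1}A)\to H_n(GL_nA)\big).\tag{1.1}$$
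The second sends $\{a_1,\dots,a_n\}$ to the torus class of the matrices $\operatorname{diag}(1,\dots,a_i,\dots,1)$. Composing with the Hurewicz map gives the *Suslin–Hurewicz map*
$$\psi_n:K_n(A)\longrightarrow K_n^M(A).$$
The composite $K_n^M(A)\to K_n(A)\to K_n^M(A)$ is multiplication by $\pm(n-1)!$, so the image of $\psi_n$ contains $(n-1)!\,K_n^M(A)$. Suslin conjectured equality for infinite fields [Su1, p. 370]. Asok, Fasel and Williams proposed extending the conjecture to local rings with infinite residue field [AFW].

**Previous results.** The cases $n\le2$ are immediate.

- For $n=3$, Suslin showed that the conjecture is equivalent to Milnor's conjecture on quadratic forms in degree 3. This was proved by Merkurjev–Suslin and by Rost; see [AFW] for the history.
- Asok–Fasel–Williams [AFW] proved the case $n=5$, and Röndigs [R] the case $n=4$. Both treat essentially smooth local algebras over infinite fields of characteristic $\ne2,3$.
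- For odd $n\geq3$ and fields of characteristic $\neq2$, the image lies in $2K_n^M$ [AF].

The general case is recorded as open in August 2026 in [LY, Remark 3.3.14].

**New results.**

**Theorem A.** *For every infinite field $F$ and every $n\ge1$, the image of $\psi_n:K_n(F)\to K_n^M(F)$ is $(n-1)!\,K_n^M(F)$.*

**Theorem B.** *Let $k$ be an infinite field and $n\geq1$. The equality $\operatorname{im}\psi_n=(n-1)!\,K_n^M(A)$*

1. *holds for every local $k$-algebra $A$ if $(n-1)!\ne0$ in $k$;*
2. *holds for every regular local $k$-algebra $A$, in any characteristic;*
3. *fails for $A=k[x_1,\dots,x_n]/(x_1,\dots,x_n)^2$ if $(n-1)!=0$ in $k$.*

This identifies the undetermined term in Asok and Fasel's description of the first unstable $\mathbb A^1$-homotopy sheaf of $BSL_r$.

**Corollary C.** *Over an infinite perfect field of characteristic $\neq2$, and for every $r\ge2$, there is an exact sequence*
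$$0\to \mathbf U_r\to\pi_r^{\mathbb A^1}(BSL_r)\to\mathbf K^Q_r\to0.$$
*Here $\mathbf U_r=\mathbf K^M_{r+1}/r!$ for odd $r$, and $\mathbf U_r=\mathbf K^M_{r+1}/r!\times_{\mathbf K^M_{r+1}/2}\mathbf I^{r+1}$ for even $r$.*

**Method.** Our argument has a parallel in Syed's proof of a symplectic $n!$-theorem [Sy], which builds on work of Asok and Fasel. Syed passes to a universal example and reads off the factorial from the cokernel of a map to Milnor K-theory, evaluated on a sphere. Over fields where a 2-torsion error remains, he removes it with a spare factor of 2. Suslin's conjecture asks for the whole of the corresponding cokernel for $GL_n$.

We work with a different universal example, a connective cover of $p$-adic étale K-theory over $\mathbb Z[1/p]$. On this cover the Chern class $c_n$ becomes a stable operation (§3). On fields, a stable operation is divisible by its degree on the sphere, up to an error killed by 2 (§4). For $n\ge5$, the universal class itself supplies the spare factor of 2.

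Borrowed ideas include the use of products of symbols and Bott elements (compare Kahn [Ka]) and the Dwyer–Friedlander model $\mathbb{RP}^\infty\vee S^1$ for $\operatorname{Spec}\mathbb Z[1/2]$ [DF].

## 2. Preliminaries

Fix $n\ge3$ and a prime $p$. Cohomology is étale cohomology, continuous for $p$-adic coefficients. We write $(u)$ for the Kummer class of a unit $u$, and $\rho$ for $(-1)$ modulo 2.

### 2.1. Galois cohomology

Let $K$ be a field of characteristic $\ne p$. The norm residue theorem of Voevodsky and Rost [V] says that $K_i^M(K)/p^s\cong H^i(K,\mathbb Z/p^s(i))$. Symbols lift to $\mathbb Z_p$-coefficients, so we have the following consequences.

- **(N1)** The map $H^i(K,\mathbb Z_p(i))\to H^i(K,\mathbb Z/p^s(i))$ is onto. Hence $H^{i+1}(K,\mathbb Z_p(i))$ is torsion-free.
- **(N2)** If $\mu_{p^\infty}\subset K$, every $H^i(K,\mathbb Z_p(j))$ is torsion-free. A generator $\zeta$ of $\mathbb Z_p(1)$ identifies it with the $p$-adic completion of $K_i^M(K)$.
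- **(N3)** For $p=2$, the operation $Sq^2$ on $H^i(K,\mathbb Z/2)$ is multiplication by $\binom i2\rho^2$. This follows from the Cartan formula and $(u)^2=\rho\,(u)$.

### 2.2. Sheaves

A *sheaf* is a hypercomplete sheaf on the big pro-étale site of affine schemes over $S=\operatorname{Spec}\mathbb Z[1/p]$, with the usual cardinal bound. See [BS], and [BBX, §3] for K-theory in this setting.

Every object is covered by a weakly contractible one. Evaluation on weakly contractible objects is exact. For a presheaf taking finite disjoint unions to products, sheafification does not change the values on these objects. Thus connectivity statements can be checked on them, and Postnikov towers converge.

For a sheaf of spectra $\mathcal E$, we write $\underline\pi_a\mathcal E$ for its homotopy sheaves and $\pi_a\mathcal E(A)$ for the homotopy groups of its sections over $A$. For an abelian sheaf $M$, we write $M[b]$ for the shifted Eilenberg–Mac Lane sheaf, so that $\pi_aM[b](A)=H^{b-a}(A,M)$.

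Let $\mathcal K$ be the sheaf of ring spectra associated with $A\mapsto K(A)^\wedge_p$, where $K(A)$ is connective K-theory. By the rigidity theorems of Gabber and Suslin [Ga1, Su2],
$$\underline\pi_{2j}\mathcal K=\mathbb Z_p(j)\quad(j\ge0),$$
the other homotopy sheaves vanish, and locally the homotopy ring is polynomial on a Bott element. Put
$$\mathcal K_j=\tau_{\ge2j}\mathcal K,\qquad X_j=\Omega^\infty\mathcal K_j.$$
The product lifts uniquely to maps $\mathcal K_i\otimes\mathcal K_j\to\mathcal K_{i+j}$.

The sections of these sheaves are $p$-complete, so their homotopy groups are derived $p$-complete. Such groups are $\mathbb Z_p$-modules, additive maps between them are $\mathbb Z_p$-linear, and such a map is onto if it is onto modulo $p$.

## 3. The universal Chern class

On a weakly contractible $A$, the space $X_1(A)$ is the $p$-completion of $BGL(A)^+$. So $BGL\to X_1$ is an isomorphism on mod $p$ homology sheaves. The universal étale Chern classes therefore extend uniquely to classes
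$$c_j\in\tilde H^{2j}(X_1,\mathbb Z_p(j)),$$
which satisfy the Whitney formula. Let $s_j$ be the $j$-th Newton polynomial in these classes, that is, the sum of the $j$-th powers of the Chern roots.

Completing $B\mathbb G_m\to BGL$ gives a map $K(\mathbb Z_p(1),2)\to X_1$. Let $\beta$ be its restriction to $T=\Sigma K(\mathbb Z_p(1),1)$, and put $t=c_1(\beta)$. Since $T$ is a suspension, $t^2=0$. Locally, a generator $\zeta$ of $\mathbb Z_p(1)$ gives a mod $p$ homology equivalence $S^2\to T$. The restriction of $\beta$ along it is the Bott element $\beta_\zeta$.

**Lemma 3.1.** *For a pointed map $v:Y\to X_1$ and $j\ge2$, the product $\beta v:T\wedge Y\to X_1$ satisfies*
$$c_j(\beta v)=(-1)^{j-1}t\,s_{j-1}(v),\qquad s_j(\beta v)=j\,t\,s_{j-1}(v).$$
*In particular, $s_j$ and $c_j$ act on $\underline\pi_{2j}X_1=\mathbb Z_p(j)$ by $\pm j!$ and $\pm(j-1)!$, respectively.*

*Proof.* It suffices to prove the formulas modulo $t^2$ on $K(\mathbb Z_p(1),2)\times X_1$, and hence on $B\mathbb G_m\times BGL_N$ for all $N$. There the product is $(\mathcal L-1)(V-N)$, where $\mathcal L$ and $V$ are the universal bundles. If the $x_i$ are the Chern roots of $V$, its total Chern class is
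$$\prod_i\frac{1+x_i+t}{(1+x_i)(1+t)}\equiv1+t\sum_i\Big(\frac1{1+x_i}-1\Big).$$
Its $j$-th Newton class is $\sum_i\big((x_i+t)^j-x_i^j-t^j\big)\equiv jt\sum_ix_i^{j-1}$. The last assertion follows by applying the formulas to $\beta_\zeta^j$. ∎

From now on,
$$m=\lfloor n/2\rfloor+1.$$
Thus $n<2m\le n+2$ and $m<n$.

**Proposition 3.2.** *The restriction of $c_n$ to $X_m$ comes from a unique homotopy class of maps of sheaves of spectra*
$$C:\mathcal K_m\to\mathbb Z_p(n)[2n].$$
*If $p=2$ and $n\ge5$, then $C=2C'$ for some map $C':\mathcal K_m\to\mathbb Z_2(n)[2n]$.*

The topological analogue of the second assertion goes back to Stong [St].

*Proof.* By the Freudenthal theorem, the fibre of $\Sigma^\infty X_m\to\mathcal K_m$ is $4m$-connective. Since $4m>2n$, for every abelian sheaf $M$ we have
$$[\mathcal K_m,M[2n]]\cong\tilde H^{2n}(X_m,M).$$
This proves the first assertion. It also reduces the second to showing that $c_n$ vanishes in $\tilde H^{2n}(X_m,\mathbb Z/2)$.

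Put $r=n-m$ and $\ell=m-r\in\{1,2\}$, so that $n=2r+\ell$. Since $n\ge5$, we have $r\ge2$. Consider multiplication by $\beta^\ell$,
$$\mu:T^{\wedge\ell}\wedge X_r\to X_m.$$
Locally, and up to mod 2 homology equivalence, $\mu$ is the counit $\Sigma^{2\ell}\Omega^{2\ell}X_m\to X_m$. The space $\Omega^{2\ell}X_m\simeq X_r$ is $(2r-1)$-connected. By the Freudenthal theorem, the counit is an isomorphism on homotopy in degrees less than $4r+2\ell=2n$. It is onto in degree $2n$. So the cofibre of $\mu$ has no reduced mod 2 homology sheaves in degrees $\le2n$. Hence $\mu^*$ is injective on $\tilde H^{2n}(-,\mathbb Z/2)$.

By Lemma 3.1, $\mu^*c_n$ is a multiple of the class $s_{2r}$ of $X_r$, and $s_{2r}\equiv s_r^2\pmod 2$. A class in $\tilde H^{2r}(X_r,\mathbb Z/2)$ is determined by its effect on $\underline\pi_{2r}$. The class $s_r$ acts there by $\pm r!$, which is even. Thus $\mu^*c_n\equiv0\pmod2$. ∎

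## 4. Stable operations on fields

Call a field *admissible* if its characteristic is not $p$ and the algebraic closure of the prime field in it has finite degree. Finitely generated fields of characteristic $\neq p$ are admissible.

**Proposition 4.1.** *Let $f:\mathcal K_m\to\mathbb Z_p(n)[2n]$ be a map of sheaves of spectra. Suppose that it acts on $\underline\pi_{2n}$ by a multiple of a power $q>1$ of $p$. Let $F$ be admissible and $x\in\pi_n\mathcal K_m(F)$. Then*
$$f(x)=qy+w\quad\text{for some } y,w\in H^n(F,\mathbb Z_p(n))\text{ with }2w=0.$$

The proof occupies this section. Put $\mathcal A_j=\mathcal K_j/\mathcal K_n$ and $\mathcal A=\mathcal A_m$. A map $\mathcal K_n\to\mathbb Z/q(n)[2n]$ is determined by its effect on $\underline\pi_{2n}$. So $f$ modulo $q$ factors through a map $\bar f$ on $\mathcal A$. Define $\mathcal G$ by the fibre sequence
$$\mathcal G\to\mathcal A\xrightarrow{\ \bar f\ }\mathbb Z/q(n)[2n].$$
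We must show that, for $x\in\pi_n\mathcal A(F)$, the class $\bar f(x)$ is the reduction of a class killed by 2.

### 4.1. The top layer

For $p=2$, let $\iota:\mathbb Z/2\to\mathbb Z/q(n)$ be the inclusion.

**Lemma 4.2.** *The restriction of $\bar f$ to $\mathcal A_{n-1}=\mathbb Z_p(n-1)[2n-2]$ is null if $p$ is odd. If $p=2$, it is a composite*
$$\mathbb Z_2(n-1)[2n-2]\to\mathbb Z/2[2n-2]\xrightarrow{\ \theta\ }\mathbb Z/2[2n]\xrightarrow{\ \iota\ }\mathbb Z/q(n)[2n],$$
*where the first map is reduction and $\theta$ is an $\mathbb F_2$-linear combination of $Sq^2$ and multiplication by $\rho^2$.*

*Proof.* Put $M=\mathbb Z_p(n-1)$ and $N=\mathbb Z/q(n)$. The integral homology sheaves of the spectrum $M[0]$ in degrees $0,1,2$ are $M,\,0,\,M/2$. So there is an exact sequence
$$\operatorname{Ext}^2_{\mathbb Z}(M,N)\to[M[0],N[2]]\to\operatorname{Hom}(M/2,N).$$
Since $M$ is torsion-free, the first group is $\operatorname{Ext}^2_{\mathbb Z/q}(M/q,N)=H^2(S,\mu_q)$. We have $\operatorname{Pic}S=0$ and, by class field theory, $\operatorname{Br}S=\mathbb Z/2$.

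For odd $p$, both outer groups therefore vanish. For $p=2$, both have order two. The first is generated by the quaternion class $\iota(\rho^2)$, which gives the operation with $\theta=\rho^2$. The operation with $\theta=Sq^2$ maps to the generator of the last. ∎

### 4.2. Fields with many roots of unity

Let $k_0$ be the prime field of $F$. Choose a Galois extension $k_\infty/k_0$ with group $\Pi$, and a discrete group $\Delta$ mapping densely to $\Pi$, as follows.

| Case | $k_\infty$ | $\Pi$ | $\Delta$ |
|---|---|---|---|
| (i) $k_0$ finite | $\bar k_0$ | $\hat{\mathbb Z}$ | $\mathbb Z$ |
| (ii) $k_0=\mathbb Q$, $p$ odd | $\mathbb Q(\mu_{p^\infty})$ | $\mathbb Z_p^\times$ | $\mathbb Z$ |
| (iii) $k_0=\mathbb Q$, $p=2$ | maximal pro-2 extension unramified outside $\{2,\infty\}$ | pro-2 completion of $\Delta$ | $\langle\sigma,\gamma\mid\sigma^2\rangle$ |

The description of $\Pi$ in case (iii) is Markshaitis's theorem [Ma]; the element $\sigma$ is a complex conjugation.

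In all cases $\mu_{p^\infty}\subset k_\infty$. By [Se, II.3.3 and II.4.2], every extension $K'$ of $k_\infty$ satisfies
$$\operatorname{cd}_pK'\le1+\operatorname{trdeg}(K'/k_\infty).\tag{4.1}$$

In the next lemma, "natural" refers to all isomorphisms of fields, including those that move $k_\infty$.

**Lemma 4.3.** *Let $K$ be a field containing $k_\infty$, and let $a\ge n$.*

1. *There is a natural decomposition*
$$\pi_a\mathcal A(K)\cong\bigoplus_{j=m}^{n-1}H^{2j-a}(K,\mathbb Z_p(j)).$$
*The summand $j=n-1$ is the image of $\pi_a\mathcal A_{n-1}(K)$.*
2. *The map $\bar f$ vanishes on $\pi_a\mathcal A(K)$. Hence there is an exact sequence*
$$0\to H^{n-1}(K,\mathbb Z/q(n))\to\pi_n\mathcal G(K)\to\pi_n\mathcal A(K)\to0.$$
3. *This sequence has a natural section over each summand with $j\le n-2$.*

*Proof.* (1) A unit $u$ gives a class $[u]\in\pi_1\mathcal K_1(K)$, additive in $u$. The map $\pi_2\mathcal K_2(K)\to\pi_2\mathcal K(K)$ is injective, because $\mathcal K/\mathcal K_2$ is 2-truncated. So the Steinberg relation $[u][1-u]=0$ holds in $\pi_2\mathcal K_2(K)$.

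Let $m\le j<n$ and $i=2j-a$. If $i\ge0$, we obtain a homomorphism
$$K_i^M(K)\to\pi_a\mathcal A_j(K),\qquad\{u_1,\dots,u_i\}\mapsto[u_1]\cdots[u_i]\,\beta_\zeta^{\,a-j}.\tag{4.2}$$
The projection $\pi_a\mathcal A_j(K)\to H^i(K,\mathbb Z_p(j))$ sends this element to $\pm(u_1)\cdots(u_i)\zeta^{a-j}$. By (N2), the projection is onto modulo $p$, hence onto. It is trivially onto if $i<0$. Since this holds for all $a\ge n$, the sequences
$$0\to\pi_a\mathcal A_{j+1}(K)\to\pi_a\mathcal A_j(K)\to H^i(K,\mathbb Z_p(j))\to0$$
are exact.

By descending induction on $j$, their terms are torsion-free and $p$-adically complete. So (4.2) extends to the completion $H^i(K,\mathbb Z_p(j))$ and, up to sign, splits the sequence. The splitting is independent of $\zeta$, because $\beta_\zeta$ is $\mathbb Z_p$-linear in $\zeta$. It is therefore natural.

(2) The elements (4.2) generate $\pi_a\mathcal A(K)$ modulo $q$. Each is defined over a field $K'=k_\infty(u_1,\dots,u_i)$. By (4.1),
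$$\operatorname{cd}_pK'\le i+1<2n-a.$$
So the group $H^{2n-a}(K',\mathbb Z/q(n))$, in which $\bar f$ takes its value, is zero.

(3) Now $a=n$ and $i=2j-n\le n-4$. If $K'/k_\infty$ has transcendence degree at most $i+1$, then $\operatorname{cd}_pK'\le n-2$. Hence
$$\pi_n\mathcal G(K')\xrightarrow{\ \sim\ }\pi_n\mathcal A(K').\tag{4.3}$$
Lift the element (4.2) uniquely over $k_\infty(u_1,\dots,u_i)$, and map the lift to $\pi_n\mathcal G(K)$.

Each multilinearity or Steinberg relation involves at most $i+1$ elements of $K$. By (4.3), it also holds between the lifts. We get a homomorphism $K_i^M(K)\to\pi_n\mathcal G(K)$.

The target is an extension of a torsion-free complete group by a group killed by $q$, so it is $p$-adically complete. The homomorphism therefore extends to a section on $H^i(K,\mathbb Z_p(j))$. Uniqueness in (4.3) shows that the section is independent of $\zeta$ and natural. ∎

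### 4.3. Descent

Put $L=F\otimes_{k_0}k_\infty$. Since $F$ is admissible, $L$ is a finite product of fields containing $k_\infty$. So Lemma 4.3 applies to $L$, equivariantly for $\Delta$.

The groups $\Pi$ and $\Delta$ have the same cohomology with coefficients in discrete $p$-primary torsion $\Pi$-modules. In cases (i) and (ii), both cohomologies are the kernel and cokernel of $\gamma-1$, for a generator $\gamma$. In case (iii), compare the Mayer–Vietoris sequences for the discrete free product and the free pro-2 product [NSW, IV.1]. Hochschild–Serre descent now gives
$$R\Gamma(F,M)\simeq R\Gamma(L,M)^{h\Delta}\tag{4.4}$$
for $M=\mathbb Z/p^s(j)$. Passing to the limit gives the same for $M=\mathbb Z_p(j)$.

The resulting spectral sequence has an edge map
$$e:\ker\big(H^n(F,M)\to H^n(L,M)\big)\to H^1(\Delta,H^{n-1}(L,M)).$$
Explicitly, if $h$ is a null-homotopy of $u_L$, then $e(u)$ is the class of the cocycle $g\mapsto gh-h$.

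Suppose that a map $\phi:\mathcal E\to M[2n]$ vanishes on $\pi_n\mathcal E(L)$ and on $\pi_{n+1}\mathcal E(L)$. Then $\pi_n\operatorname{fib}(\phi)(L)$ is an extension of $\Delta$-modules, with connecting map
$$\delta_\phi:\pi_n\mathcal E(L)^\Delta\to H^1(\Delta,H^{n-1}(L,M)).$$
For $x\in\pi_n\mathcal E(F)$, a lift of $x_L$ to the fibre is a null-homotopy of $\phi(x)_L$. Comparing the two cocycles gives
$$e(\phi(x))=\pm\delta_\phi(x_L).\tag{4.5}$$

In cases (i) and (ii), put $\Delta'=\Delta$ and $F'=F$. In case (iii), let $\Delta'$ be the stabilizer of $\sqrt{-1}$, and put $F'=F\otimes\mathbb Q(\sqrt{-1})$. This subgroup contains no conjugate of $\sigma$, so it is free by the Kurosh theorem.

Thus $\Delta'$ is free in every case. By Shapiro's lemma, (4.4) and (4.5) also hold for $(F',\Delta')$. That spectral sequence has only two columns, which gives:

**(F)** *Over $F'$, the map $e$ is injective, and $H^i(F',M)\to H^i(L,M)^{\Delta'}$ is onto for all $i$.*

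Now let $x\in\pi_n\mathcal A(F)$ and $u=\bar f(x)$. By Lemma 4.3(2), $u_L=0$ and $e(u)=\pm\delta_{\bar f}(x_L)$. Each component of $x_L$ in the decomposition of Lemma 4.3(1) is $\Delta$-invariant. By Lemma 4.3(3), $\delta_{\bar f}$ kills all components except possibly the top one,
$$x'\in H^{n-2}(L,\mathbb Z_p(n-1))^\Delta.$$

If $p$ is odd, Lemma 4.2 shows that $\delta_{\bar f}$ kills $x'$ too. Then $u=0$ by (F).

Let $p=2$, and let $\bar x'$ be the reduction of $x'$ modulo 2. We have $\rho^2=0$ over $F'$ and over $L$, since these rings contain either $\sqrt{-1}$ or a finite field. By (N3), $\theta$ vanishes on their cohomology. Lemma 4.2 and naturality of connecting maps give
$$e(u)=\iota_*\varepsilon,\qquad\varepsilon=\delta_\theta(\bar x')\in H^1(\Delta,H^{n-1}(L,\mathbb Z/2)).$$
By (F), $\bar x'$ is the restriction of some $x''\in H^{n-2}(F',\mathbb Z/2)$. Applying (4.5) over $F'$ gives
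$$\varepsilon|_{\Delta'}=e(\theta x'')=0.$$
In case (i), we conclude that $u=0$. In case (iii), the next lemma completes the proof of Proposition 4.1.

### 4.4. The real place

**Lemma 4.4.** *In case (iii), let $u\in H^n(F,\mathbb Z/q(n))$. Suppose that $u_L=0$ and $e(u)=\iota_*\varepsilon$, where $\varepsilon\in H^1(\Delta,H^{n-1}(L,\mathbb Z/2))$ vanishes on $\Delta'$. Then $u$ is the reduction of a class in $H^n(F,\mathbb Z_2(n))$ killed by 2.*

*Proof.* Put $R=L^\sigma$, a finite product of fields. For a coefficient sheaf $M$ on $R$, let $M^-$ be its twist by the sign character of $L/R$. There is an exact sequence
$$0\to M\to\operatorname{Ind}_{L/R}M\to M^-\to0.\tag{4.6}$$
Since $\sigma$ inverts roots of unity, $\mathbb Z_2(j)^-\cong\mathbb Z_2(j-1)$ over $R$.

*Step 1: descent from $L$ to $R$.* Let $N=\mathbb Z_2(n)^-\cong\mathbb Z_2(n-1)$. We claim that
$$H^{n-1}(R,N)\to H^{n-1}(L,N)^\sigma\quad\text{is onto, with kernel killed by }2.\tag{4.7}$$
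The transfer shows that the kernel and cokernel are killed by 2. By (4.6), the cokernel embeds in $H^{n-1}(R,N^-)\cong H^{n-1}(R,\mathbb Z_2(n-2))$. This group is torsion-free by (N1), which proves the claim.

*Step 2: an exact sequence.* We have $B\Delta=B\langle\sigma\rangle\vee S^1$. So, by (4.4) and (4.6), the fibre of $R\Gamma(F,M)\to R\Gamma(L,M)$ is
$$R\Gamma(R,M^-)[-1]\oplus R\Gamma(L,M)[-1].$$
This gives an exact sequence, natural in $M$:
$$H^{n-1}(L,M)\xrightarrow{d}H^{n-1}(R,M^-)\oplus H^{n-1}(L,M)\xrightarrow{\partial}H^n(F,M)\to H^n(L,M).$$
Restricting to the two generating loops of $B\Delta$ associates with a pair $(a,b)$ the cocycle
$$z(a,b):\quad\sigma\mapsto a_L,\quad\gamma\mapsto b.$$
With compatible choices of signs, $e(\partial(a,b))=[z(a,b)]$, and $z(dh)$ is the coboundary of $h$.

*Step 3: decomposing $u$.* Represent $\varepsilon$ by a cocycle, and write $u=\partial(a,b)$. After changing $(a,b)$ by an element of the image of $d$, we may assume that
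$$a_L=\iota\,\varepsilon(\sigma),\qquad b=\iota\,\varepsilon(\gamma).$$
By (N1), $a$ lifts to some $\hat a\in H^{n-1}(R,N)$.

The group $H=H^{n-1}(L,N)$ is torsion-free by (N2). The map $\iota$ induces the injection $H/2\to H/q$ given by multiplication by $q/2$. Hence $\hat a_L=(q/2)h$ for some $h\in H$ reducing to $\varepsilon(\sigma)$. As $H$ is torsion-free, $h$ is $\sigma$-invariant. By (4.7), we can write
$$\hat a=(q/2)a'+w,\qquad a'_L=h,\qquad 2w=0.$$
Put $v=\partial(a'\bmod2,\ \varepsilon(\gamma))\in H^n(F,\mathbb Z/2)$. Then
$$u=\iota v+\big(\partial(w,0)\bmod q\big),\qquad e(v)=[\varepsilon].$$

The class $\partial(w,0)$ is killed by 2, so it remains to treat $\iota v$. Since $\varepsilon|_{\Delta'}=0$, property (F) gives $v_{F'}=0$. The exact sequence of the quadratic algebra $F'/F$ then gives $v=\rho\,v'$ for some $v'\in H^{n-1}(F,\mathbb Z/2)$. By (N1), lift $v'$ to $\hat v'\in H^{n-1}(F,\mathbb Z_2(n-1))$. Then $\iota v$ is the reduction of $(q/2)\,(-1)\cup\hat v'$. This class is killed by 2, because the Kummer class $(-1)$ is. ∎

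## 5. Proofs of the positive results

Let $q$ be the exact power of $p$ dividing $(n-1)!$. For a $\mathbb Z[1/p]$-algebra $A$, the map $BGL(A)^+\to X_1(A)$ and the class $c_n$ define the étale Chern class $K_n(A)\to H^n(A,\mathbb Z_p(n))$.

**Theorem 5.1.** *For every local ring $A$ containing a field of characteristic $\ne p$, the map $c_n:K_n(A)\to H^n(A,\mathbb Z/q(n))$ is zero.*

*Proof.* We may assume that $q>1$.

*Step 1: for admissible $F$, the map $C$ of Proposition 3.2 vanishes modulo $q$ on $\pi_n\mathcal K_m(F)$.*

For odd $p$, this follows from Lemma 3.1 and Proposition 4.1, since a $\mathbb Z_p$-module has no 2-torsion.

For $p=2$ and $n\ge5$, write $C=2C'$. The map $C'$ acts on $\underline\pi_{2n}$ by $\pm(n-1)!/2$. Proposition 4.1 gives $C'(x)=(q/2)y+w$ with $2w=0$. Hence $C(x)=qy$.

For $p=2$ and $n\in\{3,4\}$, we have $q=2$ and $m=n-1$. By Lemma 4.2, $C(x)\equiv\theta(\bar y)\pmod 2$, where $\bar y$ is the reduction of a class in $H^{n-2}(F,\mathbb Z_2(n-1))$. By (N1), $\bar y$ also lifts to $\mathbb Z_2(n-2)$. The Bocksteins for $\mathbb Z/4(n-1)$ and $\mathbb Z/4(n-2)$ differ by multiplication by $\rho$, and both kill $\bar y$. So $\rho\bar y=0$, and (N3) gives $\theta(\bar y)=0$.

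*Step 2: lifting K-theory classes.* K-theory commutes with filtered colimits, so we may assume that $A$ is essentially of finite type over the prime field.

The sheaf $\mathcal K_1/\mathcal K_m$ is $n$-truncated. The group $\pi_n(\mathcal K_1/\mathcal K_m)(A)$ is zero for odd $n$, and equals $H^0(A,\mathbb Z_p(n/2))$ for even $n$. The latter group also vanishes, because the residue field of $A$ is finitely generated and so its cyclotomic character has infinite image.

Thus the image of any class of $K_n(A)$ lifts to $\pi_n\mathcal K_m(A)$. If $A$ is a field, Step 1 finishes the proof.

*Step 3: local rings.* We use Hoobler's henselization trick [Ho]. Write $A=Q/I$, where $Q$ is a local ring of an affine space over the prime field. Let $B$ be the henselization of $Q$ along $I$.

Torsion étale cohomology is invariant for henselian pairs [Ga2]. So $B$ and $A$ have the same cohomology with coefficients $\mathbb Z_p(j)$. By convergence of the Postnikov tower, $\mathcal K_m(B)\simeq\mathcal K_m(A)$. It therefore suffices to show that $C$ vanishes modulo $q$ on $\pi_n\mathcal K_m(B)$.

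The ring $B$ is a filtered union of essentially smooth local domains. Let $F$ be its fraction field. By Bloch–Ogus injectivity for such local rings [BO], $H^n(B,\mathbb Z/q(n))$ injects into $H^n(F,\mathbb Z/q(n))$.

Since $B$ is normal, it contains the algebraic closure of the prime field in $F$. That subfield embeds in the finitely generated residue field of $B$. Hence $F$ is admissible, and Step 1 applies. ∎

**Lemma 5.2.** *Let $A$ be a local ring containing an infinite field of characteristic $\neq p$. Then $\psi_n(K_n(A))\subset qK_n^M(A)$.*

*Proof.* The slant product with $c_n$ gives a homomorphism
$$\omega:H_n(GL\,A)\to H^n(A,\mathbb Z/q(n)).$$
Its composite with the Hurewicz map is the Chern class of Theorem 5.1.

The class $c_n$ vanishes on $BGL_{n-1}$, so $\omega$ factors through $K_n^M(A)$ by (1.1). On the diagonal torus of $GL_n$, the class $c_n$ is the product of the $n$ first Chern classes. So the induced map sends $\{a_1,\dots,a_n\}$ to $\pm(a_1)\cdots(a_n)$, with a sign depending only on $n$.

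Theorem 5.1 therefore says that the norm residue map kills $\psi_n(K_n(A))$. The map $K_n^M(A)/q\to H^n(A,\mathbb Z/q(n))$ is an isomorphism, by [V] for fields and by [Ke, §7] for local rings containing an infinite field. ∎

**Proof of Theorem A and Theorem B(1).** An element of an abelian group is divisible by $(n-1)!$ if it is divisible by each prime-power factor $q$ of $(n-1)!$. Lemma 5.2 handles all primes different from the characteristic. This proves B(1).

If $F$ is a field of characteristic $p$, then $K_n^M(F)/q\to K_n(F)/q$ is an isomorphism by Geisser–Levine [GL]. Hence
$$\psi_n(K_n(F))\subset(n-1)!\,K_n^M(F)+qK_n^M(F)=qK_n^M(F).$$
This proves Theorem A. ∎

**Proof of Theorem B(2).** Let $F$ be the fraction field of $A$. For a regular local ring containing an infinite field, the map $K_n^M(A)\to K_n^M(F)$ is universally injective [Ke, Theorem 6.1]. In particular it is injective modulo $(n-1)!$. Now apply Theorem A and the naturality of $\psi_n$. ∎

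**Proof of Corollary C.** By [AF, Theorem 1], the stated sequences exist with a sheaf $\mathbf S_{r+1}$ in place of $\mathbf K^M_{r+1}/r!$. By [AFW, §2], $\mathbf S_{r+1}$ is the cokernel of the sheafified Suslin–Hurewicz map. Theorem B(2) identifies this cokernel with $\mathbf K^M_{r+1}/r!$. ∎

## 6. Proof of Theorem B(3)

Suppose that $k$ has characteristic $p$ with $0<p<n$. Let $W$ be a discrete valuation ring of characteristic zero with residue field $k$. Let $V$ be the free $W$-module on $x_1,\dots,x_n$, and let $\tilde A=W\oplus V$ with $V^2=0$. This is a local ring with infinite residue field, and it surjects onto $A$.

**A class in $K_n(\tilde A)$.** We use a Loday symbol [Lo]. The matrices
$$g_i=1+x_iE_{i,i+1}\in GL_n(\tilde A),\qquad i\in\mathbb Z/n,$$
commute, so they define a map $B\mathbb Z^n\to BGL(\tilde A)^+$.

Any proper subset of the $g_i$ is upper unitriangular after reordering the basis. By the additivity theorem, the map is therefore null on every proper coordinate subtorus. The torus splits stably into spheres, and the target is an infinite loop space. So the map factors through the collapse $B\mathbb Z^n\to S^n$. We obtain a class $\xi\in K_n(\tilde A)$ whose Hurewicz image is the torus class of the $g_i$.

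**A cocycle detecting it.** Write $g\in GL_N(\tilde A)$ as $(1+X(g))\bar g$, with $\bar g\in GL_N(W)$ and $X(g)\in M_N(W)\otimes V$. Then $X$ is a 1-cocycle for the conjugation action.

Let $P$ be the symmetric $n$-linear form on $M_N(W[1/p])$ with $P(Y,\dots,Y)=\operatorname{tr}\Lambda^nY$. It is invariant under conjugation. Apply $P$ and the exterior product on $V$ to the cup power $X^{\cup n}$. This is compatible with increasing $N$, and gives a homomorphism
$$\omega:H_n(GL\,\tilde A)\to\Lambda^nV[1/p]=W[1/p].$$
It kills $H_n(GL_{n-1}\tilde A)$, since $P=0$ for $N<n$.

Suppose that $h_1,\dots,h_n\in GL_n(\tilde A)$ commute, that $X(h_i)=Y_i\otimes v_i$, and that each $\bar h_i$ commutes with each $Y_j$. The torus class is the signed sum of the bar symbols $[h_{\pi(1)}|\cdots|h_{\pi(n)}]$ over all permutations $\pi$. So $\omega$ takes on it the value
$$n!\,P(Y_1,\dots,Y_n)\,v_1\wedge\dots\wedge v_n.$$
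Here $n!\,P(Y_1,\dots,Y_n)$ is the coefficient of $t_1\cdots t_n$ in $\det(\sum t_iY_i)$.

Applying this to diagonal matrices shows, by (1.1), that $\omega$ induces the map
$$D:K_n^M(\tilde A)\to W,\qquad\{a_1,\dots,a_n\}\mapsto X(a_1)\wedge\dots\wedge X(a_n).$$
Applying it to the $g_i$ gives $D(\psi_n\xi)=\pm1$.

The same formula defines a homomorphism $K_n^M(A)\to k$, because $X(a)$ and $X(1-a)$ are proportional. This homomorphism kills $(n-1)!\,K_n^M(A)$. By naturality, it takes the value $\pm1$ on $\psi_n(\xi_A)$, where $\xi_A$ is the image of $\xi$ in $K_n(A)$. Hence $\psi_n(\xi_A)\notin(n-1)!\,K_n^M(A)$. ∎

## References

- [AF] A. Asok, J. Fasel, *Algebraic vector bundles on spheres*, J. Topol. 7 (2014); arXiv:1204.4538.
- [AFW] A. Asok, J. Fasel, B. Williams, *Motivic spheres and the image of the Suslin–Hurewicz map*, Invent. Math. 219 (2020); arXiv:1804.05030.
- [BBX] T. Bachmann, R. Burklund, Z. Xu, *Motivic stable stems and Galois approximations of cellular motivic categories*, arXiv:2503.12060.
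- [BO] S. Bloch, A. Ogus, *Gersten's conjecture and the homology of schemes*, Ann. Sci. École Norm. Sup. 7 (1974).
- [BS] B. Bhatt, P. Scholze, *The pro-étale topology for schemes*, Astérisque 369 (2015).
- [DF] W. Dwyer, E. Friedlander, *Topological models for arithmetic*, Topology 33 (1994).
- [Ga1] O. Gabber, *K-theory of Henselian local rings and Henselian pairs*, Contemp. Math. 126 (1992).
- [Ga2] O. Gabber, *Affine analog of the proper base change theorem*, Israel J. Math. 87 (1994).
- [GL] T. Geisser, M. Levine, *The K-theory of fields in characteristic p*, Invent. Math. 139 (2000).
- [Ho] R. Hoobler, *The Merkuriev–Suslin theorem for any semi-local ring*, J. Pure Appl. Algebra 207 (2006).
- [Ka] B. Kahn, *K-theory of semi-local rings with finite coefficients and étale cohomology*, K-Theory 25 (2002).
- [Ke] M. Kerz, *The Gersten conjecture for Milnor K-theory*, Invent. Math. 175 (2009).
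- [Lo] J.-L. Loday, *Symboles en K-théorie algébrique supérieure*, C. R. Acad. Sci. Paris 292 (1981).
- [LY] H. Liu, F. Yang, *Adjacent non-stable layers in the $\mathbb A^1$-homotopy of the special linear tower*, arXiv:2608.02510.
- [Ma] G. N. Markshaitis, *On p-extensions with one critical number*, Izv. Akad. Nauk SSSR Ser. Mat. 27 (1963).
- [NS] Yu. Nesterenko, A. Suslin, *Homology of the full linear group over a local ring, and Milnor's K-theory*, Izv. Akad. Nauk SSSR Ser. Mat. 53 (1989).
- [NSW] J. Neukirch, A. Schmidt, K. Wingberg, *Cohomology of Number Fields*, 2nd ed., Springer, 2008.
- [R] O. Röndigs, *Endomorphisms of the projective plane and the image of the Suslin–Hurewicz map*, Invent. Math. 232 (2023); arXiv:2103.11831.
- [Se] J.-P. Serre, *Galois Cohomology*, Springer, 1997.
- [St] R. Stong, *Determination of $H^*(BO(k,\dots,\infty),\mathbb Z_2)$ and $H^*(BU(k,\dots,\infty),\mathbb Z_2)$*, Trans. Amer. Math. Soc. 107 (1963).
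- [Su1] A. Suslin, *Homology of $GL_n$, characteristic classes and Milnor K-theory*, Lecture Notes in Math. 1046 (1984).
- [Su2] A. Suslin, *On the K-theory of local fields*, J. Pure Appl. Algebra 34 (1984).
- [Sy] T. Syed, *A symplectic version of Suslin's $n!$-theorem*, arXiv preprint, 2024.
- [V] V. Voevodsky, *On motivic cohomology with $\mathbb Z/l$-coefficients*, Ann. of Math. 174 (2011).
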